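\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Pointwise Divergence of the Schr\"odinger Flow]{Pointwise Divergence of the Schr\"odinger Flow on Arbitrary Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every flat torus of dimension $d$, rational or not, the critical Sobolev exponent for almost everywhere convergence of the Schr\"odinger flow lies between $1-\frac{34}{d+40}$ and the known upper bound $1-\frac{2}{d+2}$, and that it is strictly larger than the Euclidean exponent whenever $d\geq3$. For a general torus the best previous lower bound was smaller than $\frac12$. We then show that Carleson's $H^{\frac14}$ theorem is false on the circle. Finally we prove that, at subcritical regularity, a power nonlinearity never restores convergence when it fails for the linear flow, as Compaan, Luc\`a and Staffilani expected.
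\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the behavior as $t\to0^+$ of solutions to
\begin{equation}\label{NLS}
\begin{cases} i\partial_t u+\Delta u=\mathcal N(u),\\ u(x,0)=f(x),\end{cases}
\qquad x\in\T_\Lambda \text{ or } \R^d .
\end{equation}
Here $\mathcal N$ is zero or a power nonlinearity, $\Lambda\subset\R^d$ is a lattice with dual $\Lambda^*$, and $\T_\Lambda:=\R^d/2\pi\Lambda^*$ is the flat torus whose frequencies are the points of $\Lambda$. The standard torus $\T^d$ corresponds to $\Lambda=\Z^d$. For which $s$ does $f\in H^s$ imply that $u(x,t)\to f(x)$ for almost every $x$?

For the linear equation on $\R^d$ the critical exponent is $\frac{d}{2(d+1)}$. When $d=1$, convergence for $s\geq\frac14$ is due to Carleson \cite{Carleson} and divergence for $s<\frac14$ to Dahlberg--Kenig \cite{DK}. In higher dimensions the counterexample is due to Bourgain \cite{Bourgain}, and the positive result to Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ}. Convergence at the endpoint is the subject of the recent preprints \cite{OpenAI}.

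In the periodic setting we define
$$
s^*_\Lambda:=\inf\Big\{s \,:\, \lim_{t\to0^+}e^{it\Delta}f=f \ \text{ a.e., for all } f\in H^s(\T_\Lambda)\Big\}.
$$
Building on Moyua--Vega \cite{MV}, Wang--Zhang \cite{WZ} and the Strichartz estimates of Bourgain--Demeter \cite{BD}, Compaan--Luc\`a--Staffilani \cite{CLS} obtained
\begin{equation}\label{Known}
\frac{d}{2(d+1)}\leq s^*_\Lambda\leq\frac{d}{d+2},
\end{equation}
and they noted that both bounds hold on irrational tori too. On $\T^d$ the lower bound was conjectured to be the truth \cite{EL,MYZ}. This has just been disproved by Gottlieb Fenves--Tan \cite{FT} and by Cen--Gao--Zhang \cite{CGZ}, who showed that $s^*_{\Z^d}=\frac d{d+2}$ for $d\geq2$. Their examples rest on congruences satisfied by the integers $|\xi|^2$, $\xi\in\Z^d$. These have no counterpart in a general lattice, and for a general torus \eqref{Known} has remained, to our knowledge, the best information. Notice that its two sides tend to $\frac12$ and to $1$ as $d\to\infty$.

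Since the flow on an irrational torus is not periodic in time, one could hope that the Euclidean exponent is still correct for a generic $\Lambda$. Our main theorem shows that for $d\geq3$ it is correct for no $\Lambda$ at all. Let
\begin{equation}\label{DefSigma}
\sigma_3:=\frac49,\quad \sigma_4:=\frac12,\quad \sigma_5:=\frac9{16},\quad
\sigma_d:=\max\Big(\frac35,\ 1-\frac{34}{d+40}\Big)\ \text{ for } d\geq6 .
\end{equation}

\begin{theorem}\label{MainTHM1}
Let $d\geq3$, let $\Lambda\subset\R^d$ be any lattice, and let $s<\sigma_d$. There are $f\in H^s(\T_\Lambda)\cap L^2(\T_\Lambda)$ and a sequence $t_n\to0^+$ such that
\begin{equation}\label{Divergence}
\limsup_{n\to\infty}|e^{it_n\Delta}f(x)|=\infty\quad\text{for a.e. } x .
\end{equation}
Consequently, on every flat torus of dimension $d\geq3$,
\begin{equation}\label{TwoSided}
s^*_\Lambda>\frac d{2(d+1)}\qquad\text{and}\qquad \frac2{d+2}\leq 1-s^*_\Lambda\leq\frac{34}{d+40}.
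\end{equation}
\end{theorem}

\begin{remark}
The theorem determines the order of magnitude of $1-s^*_\Lambda$, uniformly over all flat tori and with no Diophantine assumption. It does not determine the exact value of $s^*_\Lambda$, and we do not know whether this value depends on $\Lambda$. The constant $34$ has not been optimized. When $d=2$ our construction only recovers the Euclidean exponent $\frac13$.
\end{remark}

On the circle \eqref{Known} reads $\frac14\leq s^*_{\Z}\leq\frac13$, and $\frac14$ is the conjectured value; see \cite{Demeter} and the discussion in \cite{FT}. We do not settle this conjecture. However, we show that here too the Euclidean theorem has no periodic analog.

\begin{theorem}\label{MainTHM2}
There are $f\in H^{\frac14}(\T)$ and $t_n\to0^+$ for which \eqref{Divergence} holds.
\end{theorem}

The last part of the paper concerns the nonlinear equation on $\Omega^d$, where $\Omega$ is $\T$ or $\R$. It is proved in \cite{CLS} that, for subcritical data, convergence of the linear flow passes to the nonlinear one. The converse is obtained there for the one dimensional cubic equation with $\frac16<s<\frac14$, and is expected to hold in general. We confirm this.

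\begin{theorem}\label{MainTHM3}
Let $\mathcal N(z)=\pm|z|^{p-1}z$ with $p\geq3$, and let
\begin{equation}\label{Subcritical}
s>\max\Big(0,\ \frac d2-\frac2{p-1}\Big).
\end{equation}
Assume that almost everywhere convergence of the linear flow fails for some datum in $H^s(\Omega^d)$. Then, for every $f$ in a residual subset of $H^s(\Omega^d)$, there is a sequence $t_n\to0^+$ such that the solution to \eqref{NLS} satisfies $\limsup_n|u(x,t_n)|=\infty$ on a set of positive measure.
\end{theorem}

\begin{remark}
Together with \cite[Theorem 1.1]{CLS} and the linear counterexamples recalled above, this shows that the critical exponent for the cubic equation is exactly $\frac13$ on $\R^2$, $\frac12$ on $\T^2$ and $\frac35$ on $\T^3$. Moreover, if $3\leq p<9$, then by Theorem~\ref{MainTHM2} convergence fails for generic data in $H^{\frac14}(\T)$, while by \cite{CLS} it holds for all data in $H^{\frac14}(\R)$.
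\end{remark}

Let us outline the proofs. The data in Theorem \ref{MainTHM1} follow a familiar pattern. Their frequencies form a generalized arithmetic progression, so that the solution refocuses at many times, and a Galilean transformation moves the successive foci apart. This goes back to Luc\`a--Rogers \cite{LR}, and it is also the basis of the periodic examples in \cite{CLS,FT,CGZ}. We use $j$ short steps, which produce a wave packet that winds many times around the torus before it disperses, and $k$ long steps, which produce the refocusing. The resulting exponent is $\frac{j}{j+1}\cdot\frac{k+1}{k+2}$; see Proposition \ref{Construction}.

The difficulty is that the long steps have to refocus simultaneously. Their inner products, which are very large, must be within a \emph{bounded} distance of multiples of one number of the same order of magnitude. The main new ingredient is Proposition~\ref{Frames}, which says that every lattice of rank $n$ contains about $n/16$ independent vectors with this property. We select them one at a time, at random, from measures with nonnegative Fourier transform. Thanks to this positivity, each step costs only an additive constant in the relevant exponent, which is why the number of steps can be proportional to $n$. The induction starts from a spacing property of large values of theta sums, which is an idea of Bentkus--G\"otze \cite{BG}.

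For Theorem \ref{MainTHM2} we notice that the usual counterexample, placed modulo $p^2$, has $p$ good times above each point. This leaves room to align one more frequency, and the gains $1+\frac1p$ multiply over the primes. For Theorem \ref{MainTHM3} we use no smoothing effect. We perturb the datum by an almost extremizer of the linear maximal operator over a finite set of times, so that the Duhamel term can be absorbed. The extremizer is spread out by the random translations of Stein \cite{Stein}.

\subsection{Notations and terminology}
We write $e(y):=e^{2\pi iy}$ and $\|y\|:=\dist(y,\Z)$ for $y\in\R$. Tori carry their normalized measure, and
\begin{equation}\label{Flow}
e^{2\pi i\tau\Delta}f(2\pi y)=\sum_{\xi\in\Lambda}\widehat f(\xi)\,e\big(\xi\cdot y-\tau|\xi|^2\big).
\end{equation}
The symbol $\#$ denotes cardinality and $\E$ expectation. The constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on the lattice and on fixed parameters such as $d,j,k,s$. They never depend on the large parameters $c,D,L,M,N$.

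\section{Preliminaries}

We first reduce divergence to the construction of trigonometric polynomials. This is a standard gliding hump argument.

\begin{lemma}\label{Gluing}
Let $s\geq0$. Assume that for every $R\geq1$ there are a trigonometric polynomial $F$ on $\T_\Lambda$ and a finite set $\cT\subset(0,1/R)$ such that
$$
\|F\|_{H^s}\leq\frac1R,\qquad \max_{t\in\cT}|e^{it\Delta}F(x)|\geq R\quad\text{for every }x .
$$
Then \eqref{Divergence} holds for some $f\in H^s(\T_\Lambda)$ and some $t_n\to0^+$.
\end{lemma}

\begin{proof}
Choose inductively $F_\nu,\cT_\nu$ corresponding to
$$
R_\nu:=2^\nu\Big(1+\sum_{\nu'<\nu}\#\cT_{\nu'}\Big)+\sum_{\nu'<\nu}\|\widehat{F_{\nu'}}\|_{\ell^1}.
$$
Let $f:=\sum_{\nu\geq1}F_\nu\in H^s$ and $G_\nu:=\sum_{\nu'>\nu}F_{\nu'}$. Then
$$
\sum_\nu\sum_{t\in\cT_\nu}\|e^{it\Delta}G_\nu\|_{L^2}\leq\sum_{\nu'}\frac1{R_{\nu'}}\sum_{\nu<\nu'}\#\cT_\nu\leq1,
$$
so $\max_{t\in\cT_\nu}|e^{it\Delta}G_\nu|\to0$ a.e. The flow of each earlier term $F_{\nu'}$ is bounded by $\|\widehat{F_{\nu'}}\|_{\ell^1}$. Hence $\max_{t\in\cT_\nu}|e^{it\Delta}f|\geq2^\nu-o(1)$ a.e., and we let $t_n$ enumerate $\bigcup_\nu\cT_\nu$.
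\end{proof}

The next lemma says that a rotation with well separated speeds passes close to every point. Only the sizes of the speeds matter, not their arithmetic.

\begin{lemma}\label{Odometer}
Let $L_1,\dots,L_r\geq1$, $P_i:=L_1\cdots L_i$, and $w_i\in[1/P_i,2/P_i]$. For every $z\in\R^r$ there is an integer $1\leq a\leq2rP_r$ such that
$$
\|z_i-aw_i\|\leq\frac{4r+2}{L_i},\qquad i=1,\dots,r .
$$
\end{lemma}

\begin{proof}
Since $\lceil P_i\rceil w_i\geq1$, we can choose integers $a_r,a_{r-1},\dots,a_1$, in this order, with $1\leq a_i\leq\lceil P_i\rceil$ and
$$
\|z_i-(a_i+\dots+a_r)w_i\|\leq w_i\leq 2/L_i .
$$
Let $a:=a_1+\dots+a_r$. It remains to notice that, for $i\geq2$, we have $(a_1+\dots+a_{i-1})w_i\leq2rP_{i-1}w_i\leq4r/L_i$.
\end{proof}

We close with two facts about the restriction spaces $X^{s,\frac12+}_\delta$ of functions on $\Omega^d\times[0,\delta]$. They are used only in Section \ref{SecNonlinear}. First, the usual transference principle (see \cite[Lemma 2.1]{CLS}) comes from the representation
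\begin{equation}\label{Transference}
F(\cdot,t)=\int_\R e^{i\lambda t}e^{it\Delta}f_\lambda\,d\lambda\quad(0\leq t\leq\delta),
\qquad
\int_\R\|f_\lambda\|_{H^s}\,d\lambda\lesssim\|F\|_{X^{s,\frac12+}_\delta},
\end{equation}
which follows from Fourier inversion in $t$ and the Cauchy--Schwarz inequality. The constant does not depend on $\delta$.

Second, let $p\geq3$ and assume \eqref{Subcritical}. Denote by $u_f$ the solution to \eqref{NLS} and by $\mathcal Df:=u_f-e^{it\Delta}f$ its Duhamel part. The local theory in \cite[Lemmata 2.4 and 3.4]{CLS} gives the following. For all $R,\varepsilon>0$ there is $\delta>0$ such that $u_f$ exists on $[0,\delta]$ whenever $\|f\|_{H^s}<R$, and
\begin{equation}\label{Lipschitz}
\|\mathcal Df-\mathcal Dg\|_{X^{s,\frac12+}_\delta}\leq\varepsilon\|f-g\|_{H^s},\qquad\|f\|_{H^s},\ \|g\|_{H^s}<R .
\end{equation}
Indeed, those lemmata bound the left hand side by $C\delta^{\theta}R^{p-1}\|u_f-u_g\|_{X^{s,\frac12+}_\delta}$ for some $\theta>0$.

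\section{Linear Results}

\subsection{The Linear Schr\"odinger Equation on $\T_\Lambda$ (Theorem \ref{MainTHM1})}

We say that a lattice $\Gamma$ in a Euclidean space \emph{has $k$--frames} if there is $A\geq1$ with the following property. For arbitrarily large real numbers $c$, there are $\gamma_1,\dots,\gamma_k\in\Gamma$ and a positive definite symmetric matrix $B$ with integer entries such that
\begin{equation}\label{DefFrame}
|B_{il}|\leq A,\qquad|\gamma_i\cdot\gamma_l-cB_{il}|\leq A,\qquad i,l=1,\dots,k .
\end{equation}

\begin{proposition}\label{Frames}
A lattice of rank $n$ has $k$--frames if $n\geq16k-7$, and also if $k\in\{1,2\}$ and $n\geq k$.
\end{proposition}

The proof occupies the last part of this subsection. We first show how frames produce large solutions.

\begin{proposition}\label{Construction}
Let $k\geq1$, $1\leq j\leq k+2$ and $j<d$. Assume that every lattice of rank $d-j$ has $k$--frames, and let
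$$
\sigma:=\frac j{j+1}\cdot\frac{k+1}{k+2}.
$$
Let $\Lambda\subset\R^d$ be any lattice. For arbitrarily large $N$ there are a trigonometric polynomial $F\neq0$ on $\T_\Lambda$, with frequencies $|\xi|\lesssim N$, and a finite set $\cT$ of times $0<t\lesssim N^{-\frac2{j+1}}$, such that
$$
\max_{t\in\cT}|e^{it\Delta}F(x)|\gtrsim N^\sigma\|F\|_{L^2}\qquad\text{for every }x .
$$
\end{proposition}

\begin{proof}
Let $r:=k+j$. Fix linearly independent $g_{k+1},\dots,g_r\in\Lambda$ and let $W$ be their real span. The orthogonal projection $\Gamma$ of $\Lambda$ onto $W^\perp$ is a lattice of rank $d-j$. Take $\gamma_1,\dots,\gamma_k\in\Gamma$ as in \eqref{DefFrame}, with $c$ large. Since $B$ belongs to a fixed finite set of positive definite matrices, the eigenvalues of the Gram matrix of the $\gamma_i$ are all $\sim c$.

For $i\leq k$ let $g_i\in\Lambda$ project onto $\gamma_i$. Subtracting an integer combination of $g_{k+1},\dots,g_r$, we may assume that the vector $g_i-\gamma_i\in W$ has length $O(1)$. Then $g_1,\dots,g_r$ are linearly independent, and
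\begin{equation}\label{AlmostRational}
\dist(g_i\cdot g_l,\,c\Z)\lesssim1,\qquad i,l=1,\dots,r .
\end{equation}

Define $L,M,N$ by
$$
L^{k+2}=M^j,\qquad c=L^kM^{j+2},\qquad N:=M^{j+1}.
$$
Then $1\leq L\leq M$, because $j\leq k+2$. Let $L_i:=L$ for $i\leq k$ and $L_i:=M$ for $i>k$, and let $P_i:=L_1\cdots L_i$. We record the identities
\begin{equation}\label{Identities}
L\sqrt c=\frac c{P_{k+1}}=N,\qquad\frac{\sqrt c}{P_k}=LM,\qquad\frac c{P_r}=M^2,\qquad P_r=N^{2\sigma}.
\end{equation}

Next we choose the velocity. Let $v_0$ be the vector in the real span of the $g_i$ such that $v_0\cdot g_i=\frac{3c}{4P_i}$ for all $i$. The conditions with $i>k$ show that its component in $W$ has length $\lesssim c/P_{k+1}=N\leq c$. The other conditions then give $|v_0\cdot\gamma_i|\lesssim c$, so its component in $W^\perp$ has length $\lesssim\sqrt c$. Thus $|v_0|\lesssim N$.

Let $v\in\Lambda$ satisfy $|v-v_0|\lesssim1$. By the second and third identities in \eqref{Identities} we have $|g_i|\lesssim M^{-1}c/P_i$ for every $i$. Hence, for large $c$,
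$$
w_i:=\frac{2\,v\cdot g_i}c\in\Big[\frac1{P_i},\frac2{P_i}\Big].
$$

Let $\varepsilon>0$ be a small constant. We take $F(x):=\sum_{\xi\in S}e^{i\xi\cdot x}$, where
$$
S:=\Big\{v+\sum_{i=1}^rm_ig_i \,:\, m_i\in\Z,\ 0\leq m_i\leq\varepsilon L_i\Big\}.
$$
These frequencies have size $O(N)$, and $\#S\sim P_r$. Given $x=2\pi y$, let $a$ be the integer provided by Lemma \ref{Odometer} for $z_i=g_i\cdot y$. At $\tau=a/c$ the phase in \eqref{Flow} is
$$
\big(v\cdot y-\tau|v|^2\big)+\sum_im_i(g_i\cdot y-aw_i)-\frac ac\sum_{i,l}m_im_l\,g_i\cdot g_l .
$$
The first term is the same for all $\xi\in S$. The second is $O(\varepsilon)$ modulo $1$, by the choice of $a$. By \eqref{AlmostRational} and $L\leq M$, the third is $O(\varepsilon^2M^2P_r/c)=O(\varepsilon^2)$ modulo $1$. These two implicit constants do not depend on $\varepsilon$. So, if $\varepsilon$ is small enough,
$$
|e^{2\pi i\tau\Delta}F(x)|\geq\tfrac12\#S\sim P_r^{\frac12}\|F\|_{L^2}=N^\sigma\|F\|_{L^2}.
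$$
The times used belong to $\cT:=\{2\pi a/c : 1\leq a\leq2rP_r\}$, and are $O(M^{-2})$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{MainTHM1}}
We may assume $s\geq0$. If $s<\sigma$, the polynomials of Proposition \ref{Construction}, normalized so that $\|F\|_{L^2}=N^{-(s+\sigma)/2}$, verify the hypothesis of Lemma \ref{Gluing}. So we only have to choose $j$ and $k$. By Proposition \ref{Frames} we may take
$$
(k,j)=(1,2),\quad(1,3),\quad(2,3),\quad(2,4)
$$
when $d=3$, $d=4$, $d=5$ and $d\geq6$, respectively. This gives $\sigma=\frac49,\frac12,\frac9{16},\frac35$, which is all we need for $d<12$.

If $d\geq12$ we may also take $k=\lfloor\frac{d+5}{17}\rfloor$ and $j=k+2$, since then $d-j\geq16k-7$. As $k+3\geq\frac{d+40}{17}$, we get
$$
\sigma=1-\frac2{k+3}\geq1-\frac{34}{d+40}.
$$
This proves \eqref{Divergence}. Finally \eqref{TwoSided} follows from $\sigma_d>\frac d{2(d+1)}$ and \eqref{Known}.
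\hfill$\Box$

\medskip

We turn to the existence of frames. Let $\Gamma\subset\R^n$ be a lattice of rank $n$. We call a finitely supported probability measure $\mu$ on $\Gamma$ \emph{doubly positive} if
$$
\widehat\mu(\xi):=\sum_h\mu(h)e(h\cdot\xi)\geq0\qquad\text{for all }\xi\in\R^n .
$$
Below $h,m,a,a'$ are independent random vectors with law $\mu$. We define
$$
\omega_\mu(t):=\E\,e(t\,h\cdot m)=\E\,\widehat\mu(th)\in[0,1],\qquad t\in\R .
$$
This is an even function of $t$, and it controls all the exponential sums that we need.

\begin{lemma}\label{Bias}
Let $\mu$ be doubly positive, $t\in\R$, $\xi\in\R^n$, and let $G$ be a function with $|G|\leq1$. Then
\begin{align}
\big|\E\,G(h)\,e(t\,h\cdot m+\xi\cdot m)\big|&\leq\omega_\mu(t),\label{Bias1}\\
\big|\E\,e\big(\tfrac t2|a-a'|^2+\xi\cdot(a-a')\big)\big|&\leq\omega_\mu(t)^{\frac12},\label{Bias2}\\
\max_{\gamma\in\Gamma}\mu(\gamma)=\mu(0)&\leq\omega_\mu(t).\label{Bias3}
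\end{align}
\end{lemma}

\begin{proof}
Exchanging the order of summation and using $\widehat\mu\geq0$, we get
\begin{equation}\label{Shift}
\E\,\widehat\mu(th+\xi)=\E\,\widehat\mu(tm)e(m\cdot\xi)\leq\omega_\mu(t).
\end{equation}
Averaging first in $m$ gives \eqref{Bias1}. The expectation in \eqref{Bias2} has the form $\E\,G_1(a)G_2(a')e(-t\,a\cdot a')$ with $|G_1|=|G_2|=1$. By the Cauchy--Schwarz inequality in $a'$, its squared modulus is at most $\E\,\widehat\mu(th-ta)$, and we apply \eqref{Shift} for fixed $a$. Finally, Fourier inversion and $\widehat\mu\geq0$ give $\mu(\gamma)\leq\mu(0)$, and the term $h=0$ contributes $\mu(0)$ to $\E\,\widehat\mu(th)$.
\end{proof}

Given $c\geq2$, we detect closeness to $c\Z$ with the tent function
$$
\varphi(y):=c\max\big(0,\,1-\dist(y,c\Z)\big)=\sum_{l\in\Z}\varphi_l\,e(ly/c),
\qquad
\varphi_l=\Big(\frac{\sin(\pi l/c)}{\pi l/c}\Big)^2 .
$$
Notice that $\varphi_l\geq0$, $\varphi_0=1$ and $\sum_l\varphi_l=c$. The quantity that we propagate is
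$$
\Sigma_\beta(\mu):=\sum_{l\neq0}\varphi_l\,\omega_\mu(l/c)^\beta .
$$
The following lemma starts the induction.

\begin{lemma}\label{Start}
Let $\beta>4/n$ and $\eta>0$. There is $K$ such that, for arbitrarily large $c$, some doubly positive $\mu$ supported in $\{|\gamma|\leq K\sqrt c\}$ satisfies $\Sigma_\beta(\mu)\leq\eta$.
\end{lemma}

\begin{proof}
Using a basis we identify $\Gamma$ with $\Z^n$, and we let $Q$ be the Gram matrix of this basis. Let $D$ be a large integer, and let $\mu$ be the law of the difference of two independent uniform elements of $\{1,\dots,D\}^n$. Then $\mu$ is doubly positive, $\mu\leq D^{-n}$, and
$$
\widehat\mu(t\gamma)\lesssim\prod_{i=1}^n\big(1+D\|t(Q\gamma)_i\|\big)^{-2}.
$$
For $R\geq1$ let
$$
\cA_R(t):=\big\{\gamma\in\Z^n \,:\, |\gamma_i|\leq RD \text{ and } \|t(Q\gamma)_i\|\leq R/D \text{ for all } i\big\}.
$$
Divide $(\R/\Z)^n$ into cubes of side $1/D$. At most $\#\cA_2(t)$ points $\gamma\in\supp\mu$ have $tQ\gamma$ in a given cube, as we see by subtracting one of them from the others. Summing over the cubes gives
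$$
\omega_\mu(t)\lesssim D^{-n}\#\cA_2(t).
$$

Let now $\tau:=|t-t'|>0$. The sum map on $\cA_2(t)\times\cA_2(t')$ takes $O(D^n)$ values, so it has a fiber with $\gtrsim D^{-n}\#\cA_2(t)\,\#\cA_2(t')$ elements. If $(\gamma,\gamma')$ and $(\zeta,\zeta')$ are in this fiber, then
$$
\gamma-\zeta=\zeta'-\gamma'\in\cA_4(t)\cap\cA_4(t')\subset\cA_8(\tau).
$$
On the other hand, for $\gamma\in\cA_8(\tau)$ there are $O((1+\tau D)^n)$ possibilities for the integer point nearest to $\tau Q\gamma$, and each of them confines $\gamma$ to a ball of radius $O(\frac1{\tau D})$. We arrive at the following version of the multiplicative inequality of \cite{BG}:
\begin{equation}\label{Multiplicative}
\omega_\mu(t)\,\omega_\mu(t')\lesssim D^{-n}(1+\tau D)^n\Big(1+\frac1{\tau D}\Big)^n\lesssim\Big(\tau+\frac1{\tau D^2}\Big)^n .
\end{equation}

Let $H\geq1$. By \eqref{Multiplicative}, two points of $\{\omega_\mu\geq H^{-n}\}$ are either at distance $\gtrsim H^{-2}$ or at distance $\lesssim H^2D^{-2}$. So this set meets any unit interval in measure $O(H^4D^{-2})$. Since $\beta n>4$, summing over dyadic $H$ we obtain
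$$
\int_0^\infty\psi(t)\,dt\lesssim D^{-2},\qquad\text{where}\quad\psi(t):=\frac{\omega_\mu(t)^\beta}{(1+t)^2}.
$$

Finally we choose $c$. Notice that $\Sigma_\beta(\mu)\lesssim\sum_{l\geq1}\psi(l/c)$. Let $c_0:=\varepsilon D^2$ and average over $\theta=1/c\in[1/c_0,2/c_0]$:
$$
c_0\int_{1/c_0}^{2/c_0}\sum_{l\geq1}\psi(l\theta)\,d\theta
=c_0\int_0^\infty\psi(t)\sum_{c_0t/2\leq l\leq c_0t}\frac1l\;dt\lesssim\varepsilon,
$$
with a constant independent of $\varepsilon$. If $\varepsilon$ is small in terms of $\eta$, some $c\in[c_0/2,c_0]$ gives $\Sigma_\beta(\mu)\leq\eta$. The support of $\mu$ lies in a ball of radius $O(D)=O(\sqrt{c/\varepsilon})$, and $D$ is arbitrarily large.
\end{proof}

The next lemma is the inductive step. It selects a vector of admissible length, and restricts $\mu$ to the vectors that have an admissible inner product with it.

\begin{lemma}\label{Step}
Let $c\geq2$, $0<\beta\leq\frac12$, and let $\mu$ be doubly positive with $\Sigma_\beta(\mu)\leq\eta\leq\frac14$. Let $Z\subset\Gamma$ satisfy $\#Z\leq c/16$. Then there is
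$$
\gamma\in(\supp\mu-\supp\mu)\setminus Z\qquad\text{with}\qquad\dist(|\gamma|^2,c\Z)\leq2 .
$$
If $\beta\leq\frac15$, we can also ensure that the probability measure $\mu_\gamma$ proportional to $\varphi(\gamma\cdot\zeta)\mu(\zeta)$, $\zeta\in\Gamma$, is doubly positive and satisfies
$$
\Sigma_{\beta'}(\mu_\gamma)\leq4\eta,\qquad\text{where}\quad\frac1{\beta'}=\frac1\beta-4 .
$$
\end{lemma}

\begin{proof}
Write $\omega=\omega_\mu$. Let $\gamma:=a-a'$ and consider the weight
$$
\rho(\gamma):=\varphi\big(\tfrac12|\gamma|^2\big)\,\mathbf 1_{\{\gamma\notin Z\}} .
$$
By \eqref{Bias3} we have $(c-1)\mu(0)^\beta\leq\Sigma_\beta(\mu)\leq1$, so $\mu(0)\leq(c-1)^{-2}\leq4c^{-2}$. Thus $\gamma\in Z$ with probability at most $\mu(0)\#Z\leq\frac1{4c}$. Expanding $\varphi$ and using \eqref{Bias2}, $\beta\leq\frac12$ and $\varphi\leq c$, we get
\begin{equation}\label{Mass}
\E\,\rho(\gamma)\geq1-\sum_{l\neq0}\varphi_l\,\omega(l/c)^{\frac12}-\frac14\geq\frac12 .
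\end{equation}
Any value of $\gamma$ with $\rho(\gamma)>0$ satisfies the first statement.

Let now $\beta\leq\frac15$, so that $0<\beta'\leq1$. For every fixed $\gamma$,
$$
\sum_\zeta\varphi(\gamma\cdot\zeta)\mu(\zeta)e(\zeta\cdot\xi)=\sum_l\varphi_l\,\widehat\mu(\xi+l\gamma/c)
$$
is nonnegative, and it is at least $1$ when $\xi=0$. Hence $\mu_\gamma$ is well defined and doubly positive, and
$$
0\leq\omega_{\mu_\gamma}(t)\leq\E_{h,m}\,\varphi(\gamma\cdot h)\,\varphi(\gamma\cdot m)\,e(t\,h\cdot m).
$$
We multiply by $\rho(\gamma)\leq\varphi(\frac12|\gamma|^2)$, average in $\gamma$, and expand the three tent functions:
$$
\E\,\rho(\gamma)\,\omega_{\mu_\gamma}(t)\leq\sum_{l_1,l_2,l_3\in\Z}\varphi_{l_1}\varphi_{l_2}\varphi_{l_3}\,|I(l_1,l_2,l_3)|,
$$
where
$$
I(l_1,l_2,l_3):=\E\,e\Big(t\,h\cdot m+\frac{l_1}c\,\gamma\cdot h+\frac{l_2}c\,\gamma\cdot m+\frac{l_3}{2c}|\gamma|^2\Big).
$$
We estimate $I$ in four ways, each time freezing two of the variables $h,m,a,a'$. Averaging in $(h,m)$, in $(a,h)$ and in $(a,m)$, the inequality \eqref{Bias1} gives the bounds $\omega(t)$, $\omega(l_1/c)$ and $\omega(l_2/c)$, respectively. Averaging in $(a,a')$, the inequality \eqref{Bias2} gives the bound $\omega(l_3/c)^{\frac12}$. The geometric mean of these bounds with weights $1-4\beta$, $\beta$, $\beta$, $2\beta$ yields
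$$
|I(l_1,l_2,l_3)|\leq\omega(t)^{1-4\beta}\,\omega(l_1/c)^\beta\,\omega(l_2/c)^\beta\,\omega(l_3/c)^\beta .
$$
Therefore
$$
\E\,\rho(\gamma)\,\omega_{\mu_\gamma}(t)\leq(1+\eta)^3\omega(t)^{1-4\beta}\leq2\,\omega(t)^{1-4\beta}.
$$

Let $\widetilde\E$ be the expectation for the law of $\gamma$ weighted by $\rho$ and normalized. By \eqref{Mass}, Jensen's inequality and the identity $(1-4\beta)\beta'=\beta$,
$$
\widetilde\E\big[\omega_{\mu_\gamma}(t)^{\beta'}\big]\leq\big(4\,\omega(t)^{1-4\beta}\big)^{\beta'}\leq4\,\omega(t)^\beta .
$$
Taking $t=l/c$ and summing against $\varphi_l$ over $l\neq0$, we find $\widetilde\E\,\Sigma_{\beta'}(\mu_\gamma)\leq4\eta$. So some $\gamma$ with $\rho(\gamma)>0$ has all the required properties.
\end{proof}

\subsubsection*{Proof of Proposition \ref{Frames}}
If $k=1$ we take any long vector $\gamma_1$, with $c=|\gamma_1|^2$.

If $k=2$ we may assume that $\Gamma\subset\R^2$. Let $J$ be the rotation by a right angle. For large $D$, the pigeonhole principle in $\R^2/\Gamma$ gives $\gamma_1\in\Gamma$ with $0<|\gamma_1|\leq D$ and $\dist(J\gamma_1,\Gamma)\lesssim1/D$. If these vectors stay bounded as $D\to\infty$, then $J\gamma_1\in\Gamma$ for one of them, and we use its multiples. In both cases we find arbitrarily long $\gamma_1$, and $\gamma_2\in\Gamma$, with $|\gamma_2-J\gamma_1|\lesssim1/|\gamma_1|$. Then \eqref{DefFrame} holds with $c=|\gamma_1|^2$ and $B$ the identity.

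Let now $n\geq16k-7$, and define
$$
\frac1{\beta_i}:=4(k-i)+2,\qquad i=1,\dots,k .
$$
Then $\beta_1>4/n$, $\beta_k=\frac12$, and $\beta_i\leq\frac16$ for $i<k$. Lemma \ref{Start} gives a constant $K$ and, for arbitrarily large $c$, a doubly positive $\mu_1$ supported in $\{|\gamma|\leq K\sqrt c\}$ with $\Sigma_{\beta_1}(\mu_1)\leq4^{-k}$.

Let $A:=4K^2+2$, and let $\mathcal B$ be the finite set of symmetric $k\times k$ integer matrices with entries bounded by $A$. Choose $A'\geq1$ such that every singular matrix in $\mathcal B$ annihilates a nonzero integer vector with entries bounded by $A'$.

For $i=1,\dots,k$ we apply Lemma \ref{Step} to $\mu_i$, with $\beta=\beta_i$, $\eta=4^{i-1-k}$, and with $Z$ the set of $\gamma\in\Gamma$ for which
\begin{equation}\label{Forbidden}
|z_1\gamma_1+\dots+z_{i-1}\gamma_{i-1}+z_i\gamma|\leq2kA'
\end{equation}
for some integers $|z_1|,\dots,|z_i|\leq A'$ with $z_i\neq0$. This is allowed for large $c$, since $\#Z$ is bounded independently of $c$. We obtain a vector $\gamma_i$ and, if $i<k$, the next measure $\mu_{i+1}:=(\mu_i)_{\gamma_i}$, which satisfies $\Sigma_{\beta_{i+1}}(\mu_{i+1})\leq4^{i-k}$.

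Every $\zeta\in\supp\mu_i$ satisfies $|\zeta|\leq K\sqrt c$ and $\dist(\gamma_l\cdot\zeta,c\Z)\leq1$ for $l<i$. Since $\gamma_i$ is a difference of two such vectors, and $\dist(|\gamma_i|^2,c\Z)\leq2$, there is $B\in\mathcal B$ with
$$
|\gamma_i\cdot\gamma_l-cB_{il}|\leq2,\qquad i,l=1,\dots,k .
$$

It remains to check that $B$ is positive definite. A Gram matrix is positive semidefinite, so the eigenvalues of $B$ are at least $-2k/c$. As $\mathcal B$ is finite, they are nonnegative when $c$ is large. If $B$ were singular, we would have $Bz=0$ for a nonzero integer vector $z$ with entries bounded by $A'$, and so $|\sum_lz_l\gamma_l|^2\leq2(kA')^2$. Taking the largest $i$ with $z_i\neq0$, the vector $\gamma_i$ would satisfy \eqref{Forbidden}, which we excluded.
\hfill$\Box$

\subsection{The Linear Schr\"odinger Equation on $\T$ (Theorem \ref{MainTHM2})}

We show that the maximal estimate with $\frac14$ derivatives loses an unbounded factor.

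\begin{proposition}\label{Circle}
Let $\mathcal P$ be a finite nonempty set of primes $p\geq11$, and let $N:=\prod_{p\in\mathcal P}p^2$. There is a trigonometric polynomial $F\neq0$ with frequencies in $[0,N]$ such that, for every $x\in\T$,
$$
\max_{1\leq a\leq N}\big|e^{2\pi i\frac aN\Delta}F(x)\big|\geq\frac1{10}\,N^{\frac14}\prod_{p\in\mathcal P}\Big(1+\frac1p\Big)^{\frac12}\|F\|_{L^2}.
$$
\end{proposition}

\begin{proof}
In this proof $p$ ranges over $\mathcal P$. Let $S_0$ be the set of integers $0\leq\xi<N$ such that, for each $p$,
$$
\xi\equiv1\pmod p\qquad\text{or}\qquad\xi\equiv0\pmod{p^2}.
$$
By the Chinese Remainder Theorem $\#S_0=\prod(p+1)=N^{\frac12}\prod(1+\frac1p)$, and the average of $\sum_{p\mid\xi}\frac1p$ over $S_0$ is $\sum\frac1{p(p+1)}\leq\frac1{11}$. Thus at least half of the elements of $S_0$ satisfy $\sum_{p\mid\xi}\frac1p\leq\frac15$. Among these we select a set $S$, with $\#S\geq\#S_0/20$, contained in an interval of length $N/10$. Let $\xi_0$ be the center of this interval and $F(x):=\sum_{\xi\in S}e^{i\xi x}$.

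Given $x=2\pi y$, choose an integer $b$ with $|y-b/N|\leq\frac1{2N}$, and write $b/N\equiv\sum b_p/p^2$ modulo $1$, with $b_p\in\Z$. Let $r_p$ be the integer with $|r_p|<p/2$ and $2r_p\equiv b_p\pmod p$, and put $a_p:=b_p-r_p$. Choose $1\leq a\leq N$ with $a/N\equiv\sum a_p/p^2$ modulo $1$.

If $\xi=1+pl$, then
$$
b_p\xi-a_p\xi^2\equiv r_p+pl(b_p-2a_p)\equiv r_p\pmod{p^2},
$$
while $b_p\xi-a_p\xi^2\equiv0\pmod{p^2}$ if $p^2\mid\xi$. Hence, for $\xi\in S$ and modulo $1$,
$$
\xi y-\frac aN\xi^2\equiv\Big[\sum_p\frac{r_p}{p^2}+\xi_0\Big(y-\frac bN\Big)\Big]-\sum_{p\mid\xi}\frac{r_p}{p^2}+(\xi-\xi_0)\Big(y-\frac bN\Big).
$$
The bracket does not depend on $\xi$, and the other two terms add up to at most $\frac1{10}+\frac1{40}=\frac18$ in absolute value. So the sum in \eqref{Flow} has modulus at least $\frac12\#S=\frac12(\#S)^{\frac12}\|F\|_{L^2}$, which is enough.
\end{proof}

\subsubsection*{Proof of Theorem \ref{MainTHM2}}
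Given $R\geq1$, fix an integer $K$ with $2\pi K^{-2}<1/R$. Let $F$ be as in Proposition \ref{Circle} and $F_K(x):=F(Kx)$. Then
$$
e^{it\Delta}F_K(x)=(e^{iK^2t\Delta}F)(Kx),\qquad\|F_K\|_{H^{\frac14}}\leq(2KN)^{\frac14}\|F\|_{L^2}.
$$
Thus there is a finite set $\cT\subset(0,1/R)$ such that, for every $x$,
$$
\max_{t\in\cT}|e^{it\Delta}F_K(x)|\geq\frac{(2K)^{-\frac14}}{10}\prod_{p\in\mathcal P}\Big(1+\frac1p\Big)^{\frac12}\|F_K\|_{H^{\frac14}} .
$$
The sum of the reciprocals of the primes diverges, so we can choose $\mathcal P$ such that the constant on the right hand side exceeds $R^2$. After normalizing $F_K$ we apply Lemma~\ref{Gluing}.
\hfill$\Box$

\section{Nonlinear Results}\label{SecNonlinear}

\subsection{The NLS Equation on $\T^d$ and $\R^d$ (Theorem \ref{MainTHM3})}

Let $V:=\T^d$ if $\Omega=\T$ and $V:=[0,1]^d$ if $\Omega=\R$, so that $|V|=1$. For a finite nonempty set of times $\cT$ we define
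$$
\mathcal M_\cT F(x):=\max_{t\in\cT}|F(x,t)|,\qquad
C(\cT):=\sup_{\|f\|_{H^s}\leq1}\big\|\mathcal M_\cT e^{it\Delta}f\big\|_{L^1(V)} .
$$
The constant $C(\cT)$ is finite, because $\cT$ is finite and $s>0$. By \eqref{Transference}, if $\cT\subset(0,\delta)$ then
\begin{equation}\label{FiniteEmbedding}
\|\mathcal M_\cT F\|_{L^1(V)}\lesssim C(\cT)\,\|F\|_{X^{s,\frac12+}_\delta},
\end{equation}
uniformly in $\cT$ and $\delta$. We need $C(\cT)$ to be almost attained on a set of measure comparable to one. This is a quantitative form of the maximal principle in \cite{Stein}.

\begin{lemma}\label{Spread}
There is $\kappa>0$, depending only on $d$, such that for every $\cT$ there is $h$ with $\|h\|_{H^s}\leq1$ and
$$
\big|\{x\in V \,:\, \mathcal M_\cT e^{it\Delta}h(x)\geq\kappa\,C(\cT)\}\big|\geq\kappa .
$$
\end{lemma}

\begin{proof}
Take $f$ with $\|f\|_{H^s}=1$ and $\|\mathcal M_\cT e^{it\Delta}f\|_{L^1(V)}\geq C(\cT)/2$. On $V$ the $L^1$ norm is at most twice the weak $L^2$ norm. So there is $\lambda>0$ such that
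$$
\lambda|E|^{\frac12}\geq C(\cT)/5,\qquad\text{where}\quad E:=\{x\in V:\mathcal M_\cT e^{it\Delta}f>\lambda\}.
$$
Let $m:=\lceil1/|E|\rceil$ and $g:=m^{-\frac12}\sum_{i=1}^m\pm f(\cdot-y_i)$. Here the signs and the $y_i$ are independent and uniform, with $y_i\in\T^d$ or $y_i\in[-1,1]^d$. Then $\E\|g\|_{H^s}^2=1$.

Each $x\in V$ belongs to some $E+y_i$ with probability at least $2q$, where $2q:=1-\exp(-2^{-d})$. When this happens, whatever the other signs are, one of the two choices of the $i$-th sign gives $\mathcal M_\cT e^{it\Delta}g(x)\geq\lambda m^{-\frac12}\geq C(\cT)/8$. Thus the measure $Y$ of the set of $x\in V$ with $\mathcal M_\cT e^{it\Delta}g(x)\geq C(\cT)/8$ satisfies $\E Y\geq q$.

It follows that $Y\geq\frac q2(1+\|g\|_{H^s}^2)$ for some realization. Since $Y\leq1$, this realization has $\|g\|_{H^s}^2\leq2/q$, and we take $h:=(q/2)^{\frac12}g$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{MainTHM3}}
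For every $\delta'>0$, the constants $C(\cT)$ with $\cT\subset(0,\delta')$ are unbounded. Otherwise the linear maximal operator over $(0,\delta')$ would be bounded from $H^s$ to $L^1(V)$ on smooth data. By density and translation invariance, this would give almost everywhere convergence for all data in $H^s$, against our assumption.

Fix $R>0$ and let $\mathcal U$ be the open ball of radius $R$ in $H^s$. Let $\varepsilon>0$ be a small constant, and let $\delta$ be as in \eqref{Lipschitz}. For integers $m\geq1/\delta$, let $\mathcal U_m$ be the set of $f\in\mathcal U$ such that
$$
\big|\{x\in V:\mathcal M_\cT u_f(x)>m\}\big|>\kappa/5\qquad\text{for some finite }\cT\subset(0,1/m).
$$
This set is open, since $f\mapsto\mathcal M_\cT u_f$ is continuous from $\mathcal U$ to $L^1(V)$.

We claim that it is dense in $\mathcal U$. Let $g\in\mathcal U$ and $0<\alpha<R-\|g\|_{H^s}$. Choose $\cT\subset(0,1/m)$ with $\alpha\kappa\,C(\cT)>4m$, take $h$ from Lemma \ref{Spread}, and let $f:=g+\alpha h$. Then
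$$
u_f-u_g=\alpha\,e^{it\Delta}h+(\mathcal Df-\mathcal Dg).
$$
By \eqref{Lipschitz} and \eqref{FiniteEmbedding} we have $\|\mathcal M_\cT(\mathcal Df-\mathcal Dg)\|_{L^1(V)}\lesssim\varepsilon\alpha\,C(\cT)$. So this maximal function exceeds $\alpha\kappa\,C(\cT)/2$ only on a set of measure $O(\varepsilon/\kappa)$. This is less than $\kappa/2$ if $\varepsilon$ was chosen small enough, and the choice does not depend on $\cT$.

Hence $\mathcal M_\cT(u_f-u_g)>2m$ on a subset of $V$ of measure at least $\kappa/2$. One of $\mathcal M_\cT u_f$ and $\mathcal M_\cT u_g$ must then exceed $m$ on a set of measure at least $\kappa/4$. Thus $f$ or $g$ belongs to $\mathcal U_m$, and the claim follows since $\alpha$ is arbitrarily small.

The set $\bigcap_m\mathcal U_m$ is therefore residual in $\mathcal U$. For $f$ in this set, let $\cT_m$ be the corresponding sets of times, and let $t_n\to0^+$ enumerate their union. The points $x\in V$ such that $\mathcal M_{\cT_m}u_f(x)>m$ for infinitely many $m$ form a set of measure at least $\kappa/5$, and $\limsup_n|u_f(x,t_n)|=\infty$ on this set. Since $R$ is arbitrary, the proof is complete.
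\hfill$\Box$

\end{document}
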